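# Feedback Vertex Set in Mixed Graphs in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic algorithm that decides in time $2^{O(k)}(n+m)$ whether a mixed graph with $n$ vertices and $m$ edges and arcs has a feedback vertex set of size at most $k$. Under the Exponential Time Hypothesis, this is optimal up to the constant in the exponent. The result is new already for digraphs, where the best known bound was $2^{O(k\log^* k)}(n+m)$ and the existence of a single-exponential algorithm had been open since 2008.

## 1 Introduction

Destroying all cycles by deleting few vertices looks like the same task in undirected graphs and in digraphs, but the parameterized algorithms for the two cases have never had comparable running times. A *feedback vertex set (FVS)* is a set of vertices that meets every cycle, and the problem FVS asks for one of size at most $k$. Both cases are contained in FVS for *mixed graphs*, which may have undirected edges as well as arcs. *We show that all three problems can be solved in single-exponential time.*

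More precisely, given a mixed graph with $n$ vertices and $m$ edges and arcs, our algorithm finds an FVS of size at most $k$, or reports that there is none, in time $2^{O(k)}(n+m)$ (Theorem 13). Unless the Exponential Time Hypothesis (ETH) fails, time $2^{o(k)}n^{O(1)}$ is impossible, even for undirected graphs or for digraphs [5].

For undirected graphs, single-exponential algorithms go back to Dehne et al. [6] and Guo et al. [7]. For digraphs, Chen et al. [3] obtained time $4^kk!\,n^{O(1)}$ and asked whether single-exponential time is possible. Lokshtanov, Ramanujan and Saurabh [9] made the dependence on the input size linear, and Xiong and Xiao [13] reached $k!\,2^{o(k)}(n+m)$. In 2026, Lokshtanov, Saurabh and Xue [11] gave single-exponential algorithms for planar digraphs. Lokshtanov, Ramanujan and Saurabh [10] then removed the factorial for all digraphs, with running time $2^{O(k\log^*k)}(n+m)$, and left open whether the factor $\log^*k$ can be eliminated. For mixed graphs, Bonsma and Lokshtanov [1] gave an algorithm with running time $O(47.5^kk!\,n^4)$, and we know of no improvement of its parameter function.

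The closest earlier work is [10]. As there, we fix one canonical optimum whose cuts are important separators in every legal processing order, and we repeatedly discard sets that are closed under reachability. Section 4 extends this idea to mixed graphs. The algorithm of [10] pays for every solution vertex on each of $\log^*k$ levels of recursion. Our main new ingredient is a search procedure in which the payments of a solution vertex form a geometric series. We also use the path contraction of [1] and the recursive compression of [9].

Section 2 contains definitions and Section 3 an informal outline. Section 4 constructs the canonical solution, and Section 5 deals with undirected edges. The search procedure is in Section 6. Section 7 derives the main theorem.

## 2 Preliminaries

A mixed graph $G=(V,E,A)$ has edge set $E$ and arc set $A$. Loops and parallel edges or arcs are allowed. A *walk* may traverse edges in either direction and arcs only forward. A *cycle* is a closed walk of positive length that repeats no edge or arc, and no vertex apart from its ends. A closed walk that uses an arc contains a cycle through that arc. A vertex $b$ is an *out-neighbor* of $a$ if $ab\in E$ or $(a,b)\in A$. We write $N^+(U)$ for the set of out-neighbors of $U$ outside $U$.

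Consider a digraph with a vertex set $W$ and a vertex $r\notin W$. An *$(r,W)$-separator* is a set of vertices outside $W\cup\{r\}$ that meets all paths from $r$ to $W$. Its *reach* is the set of vertices reachable from $r$ after its deletion. A separator is *important* [12] if it is inclusion-minimal and no separator of at most the same size has a strictly larger reach. For every separator $S$ there is an important separator of size at most $|S|$ whose reach contains that of $S$.

**Theorem 1 ([4, Lemma 4.2])** *There are at most $4^p$ important $(r,W)$-separators of size at most $p$, and they can be listed in time $2^{O(p)}(n+m)$.*

A *cut from* a vertex set $Y$ is any vertex set that meets all paths from $Y$ to $W$. It may intersect $Y$ and $W$. A set $D$ is *closest* if it is the only cut from $D$ of size at most $|D|$. The following is standard; see [8].

**Proposition 2** *Some minimum cut from $Y$ is closest. This cut, and equally many disjoint paths from $Y$ to $W$, can be found in time $O(|Y|(n+m))$.*

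We describe the main algorithm as a deterministic procedure that reads *advice* bits. Every fact it needs about a fixed, unknown solution is taken from the advice, and in the end we try all advice strings. A positive integer $q$ costs $O(1+\log q)$ bits. By encoding the gaps, $q\ge1$ positions in a list of length $\ell$ cost $O(q+q\log(\ell/q))$ bits. All constants hidden by $O$ and $\Omega$ are absolute.

## 3 Outline of the algorithm

Section 7 reduces FVS to the following special case of the problem FVS/UMC of [1]. Let $W$ be an FVS of $G$, whose vertices are called *terminals*, and let $F$ be the forest $(V,E)-W$. The pair $(G,W)$ is *reduced* if no edge has both ends in $W$ and every tree of $F$ is joined to $W$ by at most two edges. If there are two, then these edges and the tree path between them form a *link*. A link is a path between two terminals or a cycle through one terminal, and every cycle without arcs is a union of links. A *solution* is an FVS $X\subseteq V\setminus W$ that meets every link.

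REDUCED FVS:
INSTANCE: A reduced pair $(G,W)$ and an integer $k$.
TASK: Find a solution of size at most $k$, or report that there is none.

We show that $O(k+|W|)$ bits of advice suffice to find a canonical minimum solution $X$. For this outline, let $G$ be a digraph. We stand at a vertex $v$ and want to remove everything that $v$ reaches without passing through $X$. Call the terminals and solution vertices that it reaches its *items*. If no item is a terminal, an important separator does the job. Otherwise we try to name a vertex that splits the items, and recurse on it. Splitting off $\ell$ items, at most half of them, is worth about $\ell^{3/4}$ bits. These amounts sum to $O(k+|W|)$.

To name vertices cheaply, we grow from $v$ a binary tree whose leaves form a cut that is linked to the terminals. A node at depth $d$ costs about $d$ bits. A random descent in the tree ends in a terminal or is stopped by $X$. Hence at some depth $d$, either a constant fraction of the terminals at that depth is reachable, which yields a cheap split, or there are about $2^d/d^2$ solution vertices.

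In the second case we move to a last leaf that still reaches most items. This need not split anything. However, from the new position, the region enclosed by the cut can only be entered at vertices that reach few items. We record this by *marking* the region, and let its solution vertices pay for the move. Later trees treat marked vertices like terminals, except at small depths. A solution vertex therefore pays again only at a scale at most half as large, and its total payment is bounded.

## 4 A canonical solution: open and shut vertices

Let $(G,W)$ be a reduced pair that has a solution. Root every tree of $F$, at an end of an edge to $W$ if there is such an edge. The inner vertices of each link then form a downward path. Parents are fixed once and for all. In an induced subgraph, a vertex whose parent is missing has no parent.

A *labelled set* is a set $X\subseteq V\setminus W$ in which every vertex is labelled *open* or *shut*. A walk is *admissible* if each of its steps that starts in $X$ goes from an open vertex to its parent. Let $R(v)$ be the set of vertices that $v$ *reaches* by admissible walks, including $v$. A set $U$ is *closed* if $R(u)\subseteq U$ for all $u\in U$. We call $X$ a *labelled solution* if

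- (S1) $X$ meets every link, and
- (S2) every admissible cycle contains no arc and at most one vertex of $X$.

A solution with all vertices shut is a labelled solution. Conversely, a labelled solution is a solution, since a cycle avoiding it would be a union of links by (S2), contradicting (S1).

For a labelled solution $X$, a *cell* is a component of $(V,E)-X$. It is a tree with at most one terminal. A *block* is a maximal set of vertices that all reach each other. In a digraph, cells and blocks are single vertices.

**Proposition 3** *Every block is a single vertex of $X$, or a cell together with the open vertices whose parents lie in that cell. An arc whose tail lies in a cell has its head in a different block.*

**Proof:** The sets described partition $V$, and the vertices of each reach each other. An admissible step inside a block either uses an edge that is admissible in both directions or lies on an admissible cycle. In the first case it stays in a cell, or joins an open vertex to a parent outside $X$. In the second case, by (S2), the cycle has no arc, and it lies in one cell except for at most one open vertex, whose parent is on the cycle. □

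**Proposition 4** *A labelled solution restricts to a labelled solution of every induced subgraph. Conversely, let $X_1$ and $X_2$ be labelled solutions of $G[U]$ and $G-U$. If $U$ is closed in $G$ with respect to $X_1$, then $X_1\cup X_2$ is a labelled solution of $G$.*

**Proof:** The first statement is immediate. For the second, an admissible cycle lies inside $U$ or outside $U$. A link that meets both parts has an edge leaving $U$, and the end of this edge in $U$ belongs to $X_1$. □

We define a digraph $H$. It contains the terminals, and two *copies* $u^+,u^-$ of every other vertex $u$. For a terminal $t$ we put $t^+=t$. For every $u\notin W$ there are the following arcs:

- $(u^+,u^-)$;
- $(u^+,p^+)$, if $u$ has a parent $p$;
- $(u^-,b^+)$, for every other out-neighbor $b$ of $u$.

The *code* of a labelled set $X$ is $\hat X=\{x^+:x\text{ shut}\}\cup\{x^-:x\text{ open}\}$. Paths in $H$ that start at some $v^+$ and avoid $\hat X$, except possibly in their last vertex, correspond to admissible walks without inner terminals.

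Since $G-W$ has no cycle, no arc joins two vertices of one tree of $F$, and the trees can be ordered so that all arcs between them go forward. We number the copies tree by tree in this order. Within a tree we first list all $u^+$, children before parents, and then all $u^-$, parents before children. Let $\sigma$ be this numbering, extended to sets by summation. It increases along all arcs of $H-W$, except the arcs $(u^-,c^+)$ where $c$ is a child of $u$.

A labelled solution $X$ is *canonical* if $|X|$ is minimum and, subject to this, $\sigma(\hat X)$ is maximum. **From now on $X$ is a fixed canonical solution.** It has three basic properties.

- (C1) Every $x\in X$ lies on a *private* cycle or link, that is, one that meets $X$ only in $x$. Otherwise $X\setminus\{x\}$ would be a solution.
- (C2) If $U$ is closed, then $X\setminus U$ is canonical for $G-U$, by Proposition 4. In $G-U$, a vertex $v$ reaches exactly $R(v)\setminus U$.
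- (C3) Call a vertex *dead* if it has no walk at all to $W$. The dead vertices form a closed set, which avoids $X$ by (C1).

To *remove* $R(v)$ means to output $X\cap R(v)$, delete $R(v)$, and then delete all dead vertices. We also delete the dead vertices at the start. The symbols $G,W,X,H$ always refer to what remains. By (C2) and (C3), $X$ stays canonical, and every set $R(v)$ meets $X\cup W$.

**Lemma 5** *Let $v\notin X$ and $R(v)\cap W=\emptyset$. Then the code $S$ of $X\cap R(v)$ is an important $(v^+,W)$-separator in $H$.*

**Proof:** Let $R_0$ be the set of vertices reachable from $v^+$ in $H-\hat X$. Then $S=N^+(R_0)$, so $S$ is a separator with reach $R_0$.

Let $S'$ be any inclusion-minimal separator whose reach $R'$ contains $R_0$, and put $U=\{u:u^+\in R'\cup S'\}$. We have $S'=N^+(R')$, and $u^+$ is the only in-neighbor of $u^-$. So $S'$ is the code of a labelled set $X'\subseteq U$, and $U$ is closed with respect to $X'$. Moreover, $U$ contains $R(v)$ and no terminal, so $G[U]$ has no cycles or links. By Proposition 4, $X'\cup(X\setminus U)$ is a labelled solution. Therefore $|S'|\ge|S|$, and if equality holds, then $\sigma(S')\le\sigma(S)$.

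By Menger's theorem, it follows that $H-R_0$ contains $|S|$ paths from $S$ to $W$ that are disjoint outside $W$. Now let $S'$ be an important separator with $|S'|\le|S|$ whose reach $R'$ contains $R_0$. It has exactly one vertex on each of these paths.

Follow one of the paths from $S$ to $S'$, and suppose that it uses an arc $(u^-,c^+)$ with $c$ a child of $u$. Then $u^+$ lies in $R_0$ or precedes $u^-$ on the path, so $u^+\in R'$. Hence $c^+\notin S'$, since otherwise replacing $c^+$ by $c^-$ would enlarge the reach of $S'$. The path cannot continue to $u^+$, so it continues to $c^-$, and $\sigma(c^-)>\sigma(u^-)$. Thus every vertex of $S'$ either is the start of its path or has a larger number than that start. Since $\sigma(S')\le\sigma(S)$, we get $S'=S$. □

In the situation of Lemma 5, let $p=|X\cap R(v)|\ge1$. By Theorem 1, $O(p)$ bits of advice identify $S$, and $S$ determines $R(v)$. We write CUT$(v)$ for this way of removing $R(v)$.

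## 5 An algorithm for removing a block: sweeping routes

In this section we assume a subroutine FINISH$(u)$ that removes $R(u)$. For a cell $K$, let $b(K)$ be the number of edges between $K$ and $X$. For digraphs, the procedure of the next lemma simply calls FINISH on the out-neighbors of $y$, unless $y\in X$, and then deletes $y$.

**Lemma 6** *There is a procedure DESCEND$(y)$ that removes $R(y)$ and calls FINISH only on vertices of $R(y)$ outside the block of $y$. Let $c$ be the number of these calls. Let $b=b(K)$ if the block contains a cell $K$, and $b=0$ otherwise. Outside the calls, the procedure reads $O(1+b+c)$ bits and takes time $O((1+b+c)(n+m))$.*

**Proof:** Suppose first that the block is a single vertex $y\in X$. If $y$ is open and has a parent, we call FINISH on the parent. Then we output and delete $y$.

Otherwise the block contains a cell $K$. Let $r$ be the terminal of $K$ if there is one. If not, let $r$ be $y$ or its parent, so that $r\in K$. Naming $r$ costs $O(1)$ bits, since at most two terminals are adjacent to a tree of $F$. If $r$ dies during the procedure, we are done.

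*Routes.* A *route* is a walk from $r$ such that

- no edge is used twice in succession, and no inner vertex is a terminal;
- all steps but the last are edges, and the last step is an arc or ends in a terminal.

The prefixes of routes form a rooted tree of size $O(n+m)$, which we order lexicographically. Routes disappear when vertices are deleted. A prefix is *free* if it avoids $X$. A route is *good* if it is free except possibly for its last vertex. By (S1) and the choice of $r$, a good route ends with an arc whose tail is in $K$. Every such arc is the last step of a good route.

A *pass* runs Algorithm 1 on every child of the root of the prefix tree. The calls in Line 3 are permitted by Proposition 3. In Line 7 we have $q\ge2$, because otherwise $P$ would be good. Every route that survives a pass extends a prefix at which the pass halted.

**Algorithm 1** SWEEP$(e)$, for a prefix $e$ whose parent is free

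1. **while** some route extends or equals $e$:
2. &emsp; $P:=$ the first such route
3. &emsp; **if** $P$ is good **then** call FINISH on the last vertex of $P$
4. &emsp; **else**
5. &emsp;&emsp; $f:=$ the longest proper prefix shared by all routes that extend $e$
6. &emsp;&emsp; **if** $f$ is not free **then** *halt at* $f$ and **return**
7. &emsp;&emsp; let $e_1,\dots,e_q$ be the children of $f$, in order
8. &emsp;&emsp; run SWEEP$(e_2)$, …, SWEEP$(e_q)$, and set $e:=e_1$

We bound the number of iterations in a pass. Call an invocation of SWEEP *nonvoid* if it enters the loop. Every iteration makes a call, ends a nonvoid invocation, or starts one. The first route $P$ of a nonvoid invocation either leads to a call, or enters $X$ from $K$ by some edge. In the latter case we charge the invocation to the first such edge. Invocations nested in it handle only prefixes that branch off from $P$ to the right, so they charge other edges. Invocations that are not nested handle disjoint subtrees. As $K$ is a tree, no edge is charged twice. A pass therefore has $O(b+c)$ iterations, each reading $O(1)$ bits. We make three passes.

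*First pass.* No good route survives, so afterwards no arc has its tail in $K$. From then on the following holds.

(∗) For every edge $ax$ with $a\in K$ and $x\in X$, some route leaves $K$ by $ax$ and contains no other vertex of $X$ before its last vertex.

To see this, use (C1). If $x$ has a private link, follow it from $x$ to a terminal, in a direction that does not start with the edge $xa$. Otherwise $x$ has a private cycle with an arc. Follow it from $x$ until it has traversed an arc or met a terminal. It does not start with $xa$, since it would then stay in $K$ until it returns to $x$, and would use no arc.

By (∗), in each later pass, every surviving edge from $K$ to $X$ lies on a prefix at which the pass halts. Moreover, every such prefix contains exactly one vertex of $X$.

Let $X_K$ be the set of vertices of $X$ that are joined to $K$ by an edge. A *stub* is a component of $F-x$, for some $x\in X_K$, that is adjacent to $x$, avoids $K$, contains no tail of an arc, and has no edge to $W$. By (C1), stubs avoid $X$. If no route that leaves $K$ by $ax$ continues along a different edge $xz$, then $z$ lies in a stub.

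*Second pass.* At each halt, let $u$ be the last vertex of $f$. If $u$ is in $R(y)$ but not in the block of $y$, we call FINISH$(u)$. Afterwards the following holds.

(∗∗) If $x\in X_K$ is open and has a parent $p$, then $p$ lies in $K$ or in a stub.

Suppose not. Then $x$ is not in the block of $y$, and some route continues from $x$ to $p$. The corresponding halting prefix ends in $x$ or in the cell of $p$. In both cases $u$ is in the block of $x$, so $x$ has been deleted, a contradiction.

Let $U_0$ be the union of $K$, $X_K$ and the stubs. By (∗∗), $U_0$ is closed, and $K\cup X_K\subseteq R(y)\subseteq U_0$.

*Third pass.* At each halt, we output the last vertex of $f$ if it is in $X$. We claim that this outputs all of $X_K$. Given the claim, we can delete $X_K$ and $K$. The stubs then die, and $R(y)$ has been removed.

Let $x\in X_K$. Choose an edge $ax$ with $a\in K$, where $a$ is the parent of $x$ if that parent lies in $K$. Suppose that the halting prefix for $ax$ does not end in $x$. Then it continues along an edge $xx'$ with $x'\notin X\cup W$. No arc leaves $x$, and all edges at $x$ other than $ax$ and $xx'$ lead to stubs.

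Replace $x$ by $x'$ in $X$. Label $x'$ open if it is a child of $x$, and shut if it is the parent. In the latter case $x'\notin K$, by the choice of $a$, so $x$ was shut by (∗∗). In both cases $\sigma(\hat X)$ increases. The set $U=U_0\cup\{x'\}$ is closed for the new labelled set. By Proposition 4, we contradict canonicity once we verify (S1) and (S2) in $G[U]$.

No admissible step in $U$ is an arc, and the only possible terminal in $U$ is $r$. So it suffices to consider a link $C$ from $r$ to $r$. If $C$ contains $x$, it uses the edges $ax$ and $xx'$. If it contains $x'$, it contains the prefix leading to $x'$, and hence $x$. Thus the number of solution vertices on $C$ is unchanged, which gives (S1).

Suppose this number is at least two, and let $z$ be the lowest of these vertices before the change. Then $z\in X_K$. Its parent lies on $C$, and is neither in $K$ nor in a stub. So $z$ is shut by (∗∗). If $z=x$, then $x'$ is its parent and is shut as well. Hence the lowest solution vertex of $C$ is still shut after the change, and $C$ is not admissible. This gives (S2) and proves the claim.

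The time bound follows by recomputing the prefix tree in every iteration. □

**Proposition 7** *In the original instance, $\sum_K\max\{0,b(K)-1\}\le4|X|$, where the sum is over all cells.*

**Proof:** Consider edges $ax$ with $a\notin X$ and $x\in X$. For each $x$, there are at most three in which $a$ is a terminal or the parent of $x$. In all others $a$ is a child of $x$. A cell without a terminal has at most one such edge. In a cell with a terminal $r$, each such edge leaves the top of a component of $K-r$ that does not contain the root of its tree. This component is attached to $r$ by the lower end of a link. There are at most $|X|$ links, as they have disjoint interiors. □

## 6 An algorithm for Reduced FVS: searching with marks

We first construct the search trees. The *depth* of a node in an out-tree is the number of nodes strictly above it that have two children. The construction repeats the step of moving past a furthest minimum cut, which underlies the branching algorithm of Chen, Liu and Lu [2].

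**Lemma 8** *Let $J$ be a loopless digraph with out-degrees at most two. Let $W$ be a set of vertices of out-degree zero, and let $r\notin W$ have a path to $W$. There are out-trees $T_0\subseteq T_1\subseteq\cdots$ in $J$, rooted at $r$, with the following properties. Here $D_j$ is the leaf set of $T_j$, and $Z_j$ is the set of vertices reachable from $r$ in $J-D_j$.*

- *(T1) The nodes of $T_j$ have depth at most $j$, and its leaves outside $W$ have depth exactly $j$. All nodes of depth less than $j$ in later trees belong to $T_j$.*
- *(T2) $Z_j$ contains all inner nodes of $T_j$ and no vertex of $W$.*
- *(T3) There are $|D_j|$ disjoint paths from $D_j$ to $W$ that avoid $Z_j$.*

*The tree $T_j$ can be computed in time $O(4^j|V(J)|)$.*

**Proof:** We maintain a tree that satisfies (T2) and (T3) and whose leaf set $D$ is closest. Let $Z$ be the corresponding reachable set. The tree $T_0$ is a path from $r$ to the closest minimum cut from $\{r\}$, which is a single vertex.

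To *branch* at a leaf $y\notin W$, put $Y=(D\setminus\{y\})\cup(N^+(y)\setminus Z)$. Then $|Y|\le|D|+1$ and $N^+(Z\cup\{y\})\subseteq Y$. Let $D'$ be the closest minimum cut from $Y$. It is also a cut from $D$. By (T3), some path from $N^+(y)\setminus Z$ to $W$ avoids $D$, so $D'\ne D$. Since $D$ is closest, $|D'|\ge|D|+1$.

It follows that $|D'|=|Y|=|D|+1$, and that $y$ has two out-neighbors outside $Z\cup D$. Take $|Y|$ disjoint paths from $Y$ to $W$. Each meets $D'$ exactly once. They avoid $Z\cup\{y\}$, since they could leave that set only through $Y$. Attach the two out-neighbors to $y$, and extend every leaf along its path as far as $D'$. The new tree satisfies (T2), and the remainders of the paths give (T3).

Only the two new leaves have a larger depth, and leaves in $W$ are never extended. We obtain $T_j$ from $T_{j-1}$ by branching as long as some leaf outside $W$ has depth $j-1$. This gives (T1). Fewer than $2^j$ branchings are made in total, each using Proposition 2 with $|Y|\le2^j$. □

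We now define FINISH. It has two further parameters: a set $Q\subseteq V\setminus W$ of *hidden* vertices, and a function $h:V\to[1,\infty]$ of *marks*. The *items* and the *weight* of a vertex $u$ are
$$I(u)=\bigl(R(u)\cap(X\cup W)\bigr)\setminus Q,\qquad \omega(u)=|I(u)|.$$
A call FINISH$(v,Q,h)$ is *valid* if every $u\in R(v)$ satisfies

- (V1) if $u\in Q$, then $R(u)\subseteq Q$;
- (V2) $\omega(u)\le h(u)$.

Validity is preserved when closed sets are deleted, and when $v$ is replaced by a vertex of $R(v)$. Unless we say otherwise, calls inherit $Q$ and $h$. The procedures CUT and DESCEND work in the whole remaining graph, including its hidden vertices.

**Algorithm 2** FINISH$(v,Q,h)$

1. **while** $v$ has not been deleted:
2. &emsp; **if** $v\in X\cup W$ **then** DESCEND$(v)$
3. &emsp; **else if** $R(v)\cap W=\emptyset$ **then** CUT$(v)$
4. &emsp; **else** perform the search step of Lemma 9

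An iteration of the loop is a *step*. We regard the remaining iterations as a further call with the same $Q$ and $h$, the *continuation* of the step. In a call of weight $L=\omega(v)$, the *value* of an item $x\in I(v)$ is
$$3-L^{-1/4}-\min\{L,h(x)\}^{-1/4}\in[1,3).$$
The *potential* of a call is the total value of its items at its start. The *gain* of a step is the potential before the step, minus the potentials of its continuation and of the calls it makes, directly or through DESCEND.

Every step will make its calls on vertices of $R(v)$, with hidden sets containing $Q$ and with marks at most $h$. Each call deletes its own items. So the calls and the continuation have disjoint item sets inside $I(v)$, and no value increases. Every item thus contributes a nonnegative amount to the gain. An item that belongs to none of these calls contributes at least $1$. If a call or the continuation has weight $\ell$ with $1\le\ell\le L/2$, then its items contribute at least
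$$\ell\,(\ell^{-1/4}-L^{-1/4})\ge\ell^{3/4}/7.\tag{1}$$

**Lemma 9** *Let FINISH$(v,Q,h)$ be valid, with $v\notin X\cup W$ and $R(v)\cap W\ne\emptyset$, and put $L=\omega(v)$. Assume that valid calls on vertices $u$ with $R(u)\subsetneq R(v)$ remove $R(u)$. Then there is a step that makes only such calls, runs CUT or DESCEND at most once, and deletes an item. Its gain $g$ is $\Omega(1)$. Outside these subroutines, it reads $O(g)$ bits and takes time $O(L^2(n+m))$.*

**Proof:** Call $u\in R(v)$ *light* if $\omega(u)\le L/2$, and *heavy* otherwise. These terms refer to the weights at the start of the step.

*The trees.* Obtain $J$ from $H$ by deleting the copies of hidden vertices, and replacing each $u^-$ of out-degree above two by a directed path of copies of $u$. This path starts with $u^-$, and each of its vertices carries one of the outgoing arcs. The *owner* of a vertex of $J$ is the corresponding vertex of $G$. By (V1), $v^+$ has a path to $W$ in $J$. Apply Lemma 8 with root $v^+$, and let $j$ be minimal with $2^j\ge2L$.

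A node of $T_j$ is *clear* if no node strictly above it lies in $\hat X$. The owner of a clear node is in $R(v)$. We will use the following fact.

(†) If $q$ nodes are clear and none is above another, then their owners together have at least $q$ items.

Indeed, extend the nodes down the tree and then, by (T2) and (T3), to $W$. This gives $q$ disjoint paths. The first vertices of $\hat X\cup W$ on these paths are owned by distinct items.

*Choosing a depth.* A node of depth $d<j$ is a *stop* if its owner $u$ is a terminal or satisfies $h(u)\le2^d/8$. We have $2^d<2L$, so by (V2), the owner of a clear stop is a terminal or is light. Define three sets of nodes of depth $d$:

- $S_d$, the stops with no stop strictly above them;
- $S'_d$, the clear nodes of $S_d$;
- $B_d$, the clear nodes in $\hat X$ with no stop at or above them.

The algorithm can compute $S_d$ from $T_{d+1}$.

Descend in $T_j$ from the root, choosing children uniformly at random. A node of depth $d$ is visited with probability $2^{-d}$. The descent either meets some $S'_d\cup B_d$ with $d<j$, or its first node of depth $j$ exists and is clear. By (†), the latter has probability at most $L2^{-j}\le1/2$. Therefore
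$$\sum_{d<j}(|S'_d|+|B_d|)2^{-d}\ge\tfrac12,\qquad\text{while}\qquad\sum_{d<j}|S_d|2^{-d}\le1.$$
Put $a_d=2^d/((d+1)(d+2))$, so that $\sum_{d\ge0}a_d2^{-d}=1$. Then some $d<j$ satisfies $|S'_d|+|B_d|\ge(|S_d|+a_d)/4$. For this $d$, we have
$$\text{(A)}\quad|S'_d|\ge(|S_d|+a_d)/8\qquad\text{or}\qquad\text{(B)}\quad|B_d|\ge a_d/8.$$
The advice specifies $d$ and the applicable case below, using $O(d+1)$ bits. The algorithm computes $T_{d+1}$, in time $O(L^2(n+m))$. Note that $d+1=O(a_d^{1/4})$.

*Harvesting a list.* Suppose the algorithm knows a list $S$ of vertices, whose light members together have $\Lambda$ items, and that
$$|S|+a_d\le200\Lambda.\tag{2}$$
We show that there is a suitable step. For each light member, count its items that are not items of an earlier light member. These counts sum to $\Lambda$. So for some $i\ge0$, the number $q$ of members with a count in $[2^i,2^{i+1})$ is at least $\Lambda/4^{i+1}$.

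Call FINISH on these $q$ vertices in order. Each call has weight between $2^i$ and $L/2$, so $g\ge q2^{3i/4}/7$ by (1). By (2), naming the vertices costs $O(q+q\log(|S|/q))=O(q(i+1))$ bits. Also $d+1=O(\Lambda^{1/4})=O(q2^{i/2})$. The total is $O(g)$.

*Case A.* Suppose that at least half of the nodes in $S'_d$ have light owners. By (†), the list of owners of $S_d$ satisfies (2), and we harvest it.

Otherwise, $S'_d$ contains more than $a_d/16$ heavy terminals. They lie in distinct blocks, so one of them, $t$, reaches none of the others. We name $t$ with $O(d+1)$ bits and run DESCEND$(t)$. The item $t$ belongs to none of the calls. The other heavy terminals belong to the continuation, whose weight is less than $L/2$. By (1), $g=\Omega(a_d^{3/4})=\Omega(d+1)$.

*Case B.* Let $D$ be the set of owners of leaves of $T_{d+1}$, so that $|D|\le2^{d+1}$. Let $Z$ be the set of owners of vertices in $Z_{d+1}$ that are not in $D$. All copies of a vertex of $Z$ lie in $Z_{d+1}$. Hence
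$$v\in Z\cup D,\qquad Z\cap W=\emptyset,\qquad N^+(Z)\subseteq D\cup Q.$$
Call the vertices of $D\cap R(v)$ *exits*. Put $\beta=2^d/16$, so that $L>8\beta$. Let $\Lambda$ be the number of items that the light exits have together, and let $\Gamma=|I(v)\cap(Z\cup D)|$. The owners of $B_d$ are at least $a_d/8$ distinct items in $Z\cup D$, each with a mark above $2\beta$. In particular $\Gamma\ge1$.

If there is a heavy exit, choose one, $y$, such that all heavy exits in $R(y)$ lie in the block of $y$, and put $M=L-\omega(y)<L/2$. Otherwise put $M=0$. The choice of $y$ gives the following.

(‡) Let $z\in(Z\cup D)\cap R(y)$ lie outside the block of $y$. Then every admissible walk from $z$ stays in $Z$ until it meets a light exit or a hidden vertex.

If there is no heavy exit, the same holds for $z=v$. We apply the first of the following four cases that occurs.

*B1: $\Lambda\ge\beta/4$.* Then $D$ satisfies (2), and we harvest it.

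*B2: $M\ge\beta/4$.* We name $y$ with $O(d+1)$ bits and run DESCEND$(y)$. The continuation has weight $M$, so $g=\Omega(2^{3d/4})$ by (1).

*B3: $\Gamma+\Lambda\le\beta$.* Then $\beta\ge1$. A heavy exit exists, since otherwise $L\le\Gamma+\Lambda$. We name $y$ and run DESCEND$(y)$, where in its calls the mark of every $z\in Z\cup D$ is lowered to $\min\{h(z),\beta\}$.

These calls are valid. Their roots lie in $R(y)$ outside the block of $y$. So by (‡) and (V1), every $z\in Z\cup D$ that they reach has weight at most $\Gamma+\Lambda\le\beta$.

For each owner $x$ of a node in $B_d$, the quantity $\min\{L,h(x)\}$ was at least $2\beta$. In the calls it is at most $\beta$, because of the new marks. In the continuation it is at most $\beta$, because $M<\beta/4$. Therefore
$$g\ge\frac{a_d}{8}\bigl(\beta^{-1/4}-(2\beta)^{-1/4}\bigr)=\Omega\!\left(\frac{2^{3d/4}}{(d+1)^2}\right)=\Omega(d+1).$$

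*B4: $\Gamma+\Lambda>\beta$.* Since B1 and B2 do not apply, $\Gamma-\Lambda-M>\beta/4$. We name all light exits, and $y$ if it exists, using $O(2^d)$ bits. We call FINISH on each light exit that is still present when its turn comes.

If there is no heavy exit, then now $R(v)\subseteq Z\cup Q$, so $v$ reaches no terminal. It still has at least $\Gamma-\Lambda>0$ items, and we run CUT$(v)$. Otherwise $y$ is still present, since $\omega(y)>\Lambda$. We run DESCEND$(y)$, where its calls use the hidden set $Q\cup Z$. They satisfy (V1) by (‡), because the light exits are gone. They satisfy (V2) because weights have not increased.

Consider the items in $Z\cup D$ that belong neither to a light exit nor to the continuation. There are more than $\beta/4$ of them. Each is deleted by CUT, or lies in $Z$ and is hidden from the calls of DESCEND, or is a heavy exit in the block of $y$. So none is an item of any call, and $g>\beta/4=2^{d-6}$.

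In every case, the calls are made on light vertices or by DESCEND. Hence their roots do not reach $v$. Every case deletes an item. □

**Theorem 10** *REDUCED FVS can be solved in time $2^{O(k+|W|)}(n+m)$.*

**Proof:** Suppose that the canonical solution satisfies $|X|\le k$, and put $\kappa=k+|W|$. As long as a terminal remains, we call FINISH on one, with $Q=\emptyset$ and $h\equiv\infty$. By induction on $|R(v)|$ and Lemmas 5, 6 and 9, every valid call removes $R(v)$. So with correct advice the output is $X$.

We count the bits. The gains of all steps are nonnegative. They sum to the total potential of the top-level calls, which is at most $3\kappa$. So there are $O(\kappa)$ search steps, and they read $O(\kappa)$ bits outside CUT and DESCEND.

Every other step deletes a vertex of $X\cup W$ outside the calls it makes, so there are at most $\kappa$ of them. Every call performs a step, so there are $O(\kappa)$ calls.

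All runs of CUT together read $O(|X|)$ bits. No cell is treated by DESCEND twice, since the calls of DESCEND do not reach its block, and the block is then deleted. By Lemma 6 and Proposition 7, all runs of DESCEND together read $O(\kappa)$ bits.

Thus some advice string of length $O(\kappa)$ yields $X$, in time $2^{O(\kappa)}(n+m)$. We try all strings of this length, aborting a run that is ill-formed or exceeds this time bound. We check every output in linear time, and report failure if none is a solution of size at most $k$. □

## 7 An algorithm for FVS: compression

We first remove the assumption that the instance is reduced, following the path contraction of [1].

**Lemma 11** *Given a mixed graph $G$ with an FVS $S$, we can find an FVS of size at most $k$, or decide that there is none, in time $2^{O(k+|S|)}(n+m)$.*

**Proof:** Let $X$ be an FVS with $|X|\le k$. Guess $X\cap S$ and delete it, adjusting $k$. Add isolated vertices to $G$ and $S$ if necessary, so that $|S|>k$.

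In $(V,E)$, repeatedly discard vertices outside $S$ of degree at most one. Let $B$ be the set of remaining vertices outside $S$ of degree at least three. The remaining edges split into *connection paths*. These are paths or cycles with their ends in $S\cup B$ and no inner vertex there. By [1, Lemma 7], if $G$ has an FVS $X$ disjoint from $S$ with $|X|<|S|$, then $|B|\le3(|S|-1)$, and at most $3(|S|-1)$ connection paths avoid $X$.

Guess $X\cap B$ and delete it from $G$, again adjusting the budget. Put $W_0=S\cup(B\setminus X)$. At most $3|S|+k$ connection paths have both ends in $W_0$, since their interiors are disjoint. We abandon any guess that violates these bounds.

Guess which of these paths avoid $X$. They must include all those with a single edge, and their union must be a forest. Contract each tree of this forest to one vertex, and let $W$ be the image of $W_0$.

Every tree of $(V,E)-(S\cup B)$ has at most two edges to $S\cup B$, since otherwise it would contain a vertex of $B$. So the resulting pair is reduced, and its links are the uncontracted connection paths with both ends in $W_0$. Contracting an undirected tree does not change whether a mixed graph has a cycle. Hence for the correct guesses, the rest of $X$ is a solution. For any guesses, a solution together with the deleted vertices is an FVS of $G$.

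There are $2^{O(k+|S|)}$ guesses, each processed in linear time, and we apply Theorem 10 to each. □

For digraphs we combine this with the recursive compression theorem of [9]; see also [13, Section 1]. We use it in the following form. Let $c\ge2$ be a constant. Suppose that in a digraph with a given FVS $S$, a minimum FVS can be found, or shown to be larger than $k$, in time $O(c^k|S|(n+m))$. Then the same can be done without $S$ in time $O(c^kk(n+m))$.

**Theorem 12** *In a digraph, we can find an FVS of size at most $k$, or decide that there is none, in time $2^{O(k)}(n+m)$.*

**Proof:** Given $S$, start with $G-S$ and put back the vertices of $S$ one at a time. At each stage we know an FVS of size at most $k+1$. Applying Lemma 11 with budgets $0,\dots,k$, we find a minimum FVS or show that it is larger than $k$. This takes time $2^{O(k)}|S|(n+m)$, so the theorem of [9] applies. □

**Theorem 13** *In a mixed graph with $n$ vertices and $m$ edges and arcs, we can find an FVS of size at most $k$, or decide that there is none, deterministically in time $2^{O(k)}(n+m)$.*

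**Proof:** By Lemma 11, it suffices to find an FVS of size at most $3k$ or to reject correctly.

First find an FVS $S_1$ of the undirected graph $(V,E)$ with $|S_1|\le k$, and reject if there is none. This takes time $2^{O(k)}(n+m)$ by [7]. Loops and parallel edges are handled by subdividing every edge twice.

The edges of $G'=G-S_1$ form a forest, which we root. Build a digraph with two copies $u^+,u^-$ of each vertex $u$ of $G'$, and the following arcs:

- $(u^+,u^-)$ for every vertex $u$;
- $(u^+,p^+)$ and $(p^-,u^-)$ for every vertex $u$ with parent $p$;
- $(a^-,b^+)$ for every arc $(a,b)$ of $G'$.

A tree path goes up and then down, so every cycle of $G'$ lifts to a closed walk on copies of its vertices. Conversely, every cycle of the digraph uses an arc of the third kind. It projects to a closed walk with an arc, which contains a cycle of $G'$.

So if $G$ has an FVS of size at most $k$, then the digraph has one of size at most $2k$. Find one by Theorem 12, and reject if there is none. Its projection $S_2$ is an FVS of $G'$, and $S_1\cup S_2$ is the required set. □

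*Remark:* The same bound holds for Feedback Arc Set in digraphs. Subdivide every arc, replace every original vertex by $k+1$ twins, and apply Theorem 12. We have not optimized the constant in the exponent. It is large, so for undirected graphs the specialized algorithms remain faster.
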